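# Admissibility and recurrence for arbitrary improper priors: Brown's conjecture holds at every variance but one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown (1971) proved that a formal Bayes estimator of a normal mean with bounded risk is admissible if and only if an associated diffusion is recurrent. We settle whether this equivalence holds without a side condition. It does not: it fails in every dimension, even when the risk grows arbitrarily slowly. However, for each prior it holds at every sampling variance except possibly one. Every prior has a critical variance. Below it, the posterior mean and the predictive density are admissible, Brown's diffusion and Eaton's chain are recurrent, and the prior is a limit of proper priors with vanishing Kullback–Leibler regret. Above it, all five properties fail. The approximating priors can be chosen independently of the statistical model.

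## 1. Introduction

When is inference from an improper prior justified as a limit of inference from proper priors? Bioche and Druilhet [2] say that probabilities $\Pi_k$ converge *q-vaguely* to $\Pi$ if $a_k\Pi_k\to\Pi$ vaguely for some constants $a_k>0$. This notion does not involve the model. But they show that every improper prior is such a limit, so it cannot separate good priors from bad ones.

Berger, Bernardo and Sun [1] and Druilhet and Saint Loubert Bié [7] also require that the expected divergence between posteriors tend to zero. The classical stronger requirement, due to Blyth and Stein, is that the Bayes regret be $o(1/a_k)$. This is the requirement that yields admissibility. We determine which priors meet it.

Let $\Pi$ be any nonzero Radon measure on $\mathbb R^d$. Let $X\sim N(\theta,tI)$, let $\varphi_t$ be the $N(0,tI)$ density, and put $m_t=\Pi*\varphi_t$. Call $t$ *allowed* if $m_t$ is finite everywhere. Then $m_t$ is smooth and positive, and the posterior and its mean are
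$$Q^t_x(d\theta)=\frac{\varphi_t(x-\theta)\,\Pi(d\theta)}{m_t(x)},\qquad \delta_t(x)=x+t\nabla\log m_t(x).$$
The risk of an estimator is $R(\theta,\delta)=E_\theta|\delta(X)-\theta|^2$. A smooth positive function $m$ is called *recurrent* if the diffusion with generator $\Delta+\nabla\log m\cdot\nabla$ is recurrent.

### Previous results

Brown [3] proved that every admissible estimator has the form $\delta_t$ for some $\Pi$, and that:

* **(B1)** If $\delta_t$ is admissible, then $m_t$ is recurrent.
* **(B2)** If $m_t$ is recurrent, and $\nabla\log m_t$ is bounded on the closed convex hull of the support of $\Pi$, then $\delta_t$ is admissible.

The side condition in (B2) amounts to bounded risk on that set. Brown put forward the unrestricted equivalence as the expected general result, and we call this *Brown's conjecture*. Srinivasan [17] relaxed the side condition under regularity assumptions. The version in current use still assumes bounded drift [15, 16].

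There are several related sufficient conditions. Brown and Hwang [5] obtain admissibility from a growth condition together with a flatness condition on the prior. Brown, George and Xu [4] do the same for predictive densities. Takanashi and McAlinn [18] study recurrence criteria for prediction in infinitely divisible models. Eaton [8] considers the Markov chain that draws $X$ given $\theta$ and then draws a new $\theta$ from the posterior. Its recurrence implies almost admissibility of the posterior means of bounded functions; see also [9, 10].

### New results

Define the **critical variance**
$$\tau(\Pi)=\sup\{s>0:\ s\text{ is allowed and }m_s\text{ is recurrent}\},\qquad \sup\emptyset=0 .$$
For a finite measure $G$, with marginal $M_G$ and posterior $Q^G_x$, define the regret of using the posterior $Q_x$ of $\Pi$ by
$$\mathcal K(G)=\int \mathrm{KL}(Q_x^G\,\|\,Q_x)\,M_G(dx).$$
For an allowed $t$, consider the following properties.

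* **(R)** $m_t$ is recurrent.
* **(A)** $\delta_t$ is admissible.
* **(P)** The formal Bayes predictive density of an independent $Y\sim N(\theta,t'I)$ is admissible under Kullback–Leibler loss. Here $t'>0$ is arbitrary and fixed.
* **(E)** Eaton's chain is locally $\Pi$-recurrent.
* **(L)** There are finite measures $G_k\to\Pi$ vaguely with $\mathcal K(G_k)\to0$.

With $a_k=G_k(\mathbb R^d)$, property (L) says that $G_k/a_k\to\Pi$ q-vaguely, with expected posterior divergence $o(1/a_k)$.

**Theorem 1.** *Let $\Pi$ be any nonzero Radon measure on $\mathbb R^d$ and let $t$ be allowed. If $t<\tau(\Pi)$, all five properties hold. If $t>\tau(\Pi)$, all five fail. In particular, Brown's conjecture is true for every $t\ne\tau(\Pi)$.*

The exception cannot be removed, and "bounded" in Brown's theorem cannot be replaced by any rate of growth.

**Theorem 2.** *Let $d\ge1$ and let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing and unbounded. There is a prior on $\mathbb R^d$ with a smooth positive density such that, for $t=1$:*

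1. *$m_1$ is recurrent;*
2. *$R(\theta,\delta_1)\le C+\omega(|\theta|)$ for some constant $C$;*
3. *some estimator has strictly smaller risk than $\delta_1$ at every $\theta$.*

By Theorem 1 this prior has $\tau=1$. By scaling, every finite positive critical variance occurs.

The positive half of Theorem 1 does not need normality. Consider any experiment $(P_\theta)$ on a standard Borel sample space, indexed by a Borel subset of $\mathbb R^d$ that carries $\Pi$. Call it *$t$-localizing* if some statistic $T$ satisfies
$$A:=\sup_\theta E_\theta\, e^{|T-\theta|^2/(2t)}<\infty .$$
Write $M=\int P_\theta\,\Pi(d\theta)$. Write $\hat\psi$ and $\hat\psi_G$ for the posterior means of $\psi(\theta)$ under $\Pi$ and under $G$.

**Theorem 3.** *Suppose $\tau(\Pi)>0$. There are continuous, compactly supported $h_k:\mathbb R^d\to[0,1]$, equal to $1$ on $B(0,k)$ and depending only on $\Pi$, with the following property. Put $G_k=h_k^2\Pi$. In every experiment that is $t$-localizing for some $t<\tau(\Pi)$,*
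$$\mathcal K(G_k)\to0\qquad\text{and}\qquad \int|\hat\psi_{G_k}-\hat\psi|^2\,dM_{G_k}\to0$$
*for every Borel $\psi:\mathbb R^d\to\mathbb R^l$ with $|\psi(\theta)-\psi(\eta)|\le C(1+|\theta-\eta|)$. Any estimator of $\psi$ whose risk is nowhere larger than that of $\hat\psi$ equals $\hat\psi$ $M$-almost everywhere.*

This is a model-independent approximation of the kind sought in [2], now with a guarantee of admissibility.

**Corollary 4.**

1. *If the formal Bayes estimator from $n$ i.i.d. normal observations is admissible, it is admissible for every larger $n$.*
2. *If $0\neq\Pi'\le C\Pi$, then $\tau(\Pi')\ge\tau(\Pi)$.*
3. *If $\int_{|\theta|>2}|\theta|^{-2}(\log|\theta|)^{-2}\,\Pi(d\theta)<\infty$, then $\tau(\Pi)=\infty$. This holds in particular if $\Pi(B(0,r))=O(r^2)$.*

The hypothesis of part 3 is the growth condition of [4, 5]. So in the normal model their flatness condition can be dropped.

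For an application, consider the priors $\det(\Theta^\top\Theta)^{-(n-p-1)/2}\|\Theta\|_F^{-\gamma}\,d\Theta$ on $n\times p$ matrices, with $n\ge p+2$. They give $B(0,r)$ mass $Cr^{p^2+p-\gamma}$, so their posterior means are admissible for $p^2+p-2\le\gamma<p^2+p$. Matsuda, Komaki and Strawderman [14] left admissibility open for these priors because bounded drift was difficult to verify.

Finally, every counterexample to Brown's conjecture must have unbounded posterior variance.

**Proposition 5.** *If $m_t$ is recurrent and the posterior covariance is bounded in $x$, then $\delta_t$ is admissible.*

This proposition may overlap with [17]. We include its short proof because it locates the failure in Theorem 2. We do not give an explicit test for the remaining case, in which $t=\tau$, $m_t$ is recurrent and the posterior covariance is unbounded.

## 2. Standard facts

**Recurrence.** A *cutoff* for a ball $B$ is a compactly supported Lipschitz function $j:\mathbb R^d\to[0,1]$ equal to $1$ on $B$. The function $m$ is recurrent if and only if the infimum of $\int|\nabla j|^2m$ over cutoffs is zero for one ball, or equivalently for every ball [3; 11, §1.6; 13]. For $d=1$ this means
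$$\int_0^\infty \frac1m=\int_{-\infty}^0\frac1m=\infty .$$
For $s\le t$ we have
$$m_s\le (t/s)^{d/2}m_t. \tag{1}$$
Hence every $s<\tau(\Pi)$ is allowed, and $m_s$ is recurrent.

**Eaton's chain.** Local $\Pi$-recurrence means that, whenever $0<\Pi(S)<\infty$, the chain returns to $S$ almost surely from $\Pi$-almost every point of $S$. Put
$$D_t(h)=\int \operatorname{Var}_{Q^t_x}(h)\,m_t(x)\,dx .$$
By [10, Theorems 2.2 and 2.4], (E) holds if and only if, for every ball $B$ of positive measure,
$$\inf\{D_t(h):\ h\in L^2(\Pi)\text{ bounded},\ h\ge 1_B\}=0. \tag{2}$$

**Regret.** Let $G=h^2\Pi$ with $0\le h\in L^2(\Pi)$. Then $M_G=Q_x(h^2)M$ and $Q^G_x=h^2Q_x/Q_x(h^2)$. Jensen's inequality gives
$$\mathrm{KL}(Q_x^G\|Q_x)\ge-\log\frac{(Q_xh)^2}{Q_x(h^2)}\ge1-\frac{(Q_xh)^2}{Q_x(h^2)} .$$
In the normal model, therefore,
$$D_t(h)\le\mathcal K(h^2\Pi). \tag{3}$$
In any experiment,
$$Q_x(h^2)(\hat\psi_G-\hat\psi)=\tfrac12\iint(\psi(\theta)-\psi(\eta))(h(\theta)^2-h(\eta)^2)\,Q_x(d\theta)Q_x(d\eta).$$
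Factoring the difference of squares and applying Cauchy–Schwarz gives Eaton's inequality [8, 9]:
$$\int|\hat\psi_G-\hat\psi|^2dM_G\le\int\!\!\iint|\psi(\theta)-\psi(\eta)|^2(h(\theta)-h(\eta))^2\,Q_x(d\theta)Q_x(d\eta)\,M(dx). \tag{4}$$

**Blyth's method.** Suppose that $0\le h_k\le1$, that $h_k\to1$ pointwise, and that each $G_k=h_k^2\Pi$ is finite with finite Bayes risk. Suppose also that the left side of (4) tends to zero along $G_k$.

The $G_k$-integrated risk of an estimator $a$ exceeds the Bayes risk by $\|a-\hat\psi_{G_k}\|^2_{L^2(M_{G_k})}$. So if $a$ is at least as good as $\hat\psi$, then
$$\int|a-\hat\psi|^2\,Q_x(h_k^2)\,dM\le4\int|\hat\psi-\hat\psi_{G_k}|^2dM_{G_k}\to0 .$$
By Fatou's lemma, $a=\hat\psi$ $M$-almost everywhere.

## 3. Proof of Theorem 3

Let $j$ be a cutoff and let $h(z)$ be its average over $B(z,1)$. Put
$$\Gamma_s(z)=\int e^{-|y-z|^2/(2s)}|\nabla j(y)|^2dy>0,$$
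so that
$$\int\Gamma_s\,d\Pi=(2\pi s)^{d/2}\int|\nabla j|^2m_s. \tag{5}$$
For $a\ge0$ and $c>0$ let $\Phi(a,c)=a^2\log(a^2/c^2)-a^2+c^2$.

The next lemma is the key step. Each term on its right sides depends on only one parameter value. As a result, we will need no control on the shape of the posterior.

**Lemma 6.** *Let $0<t<s$ and put $W(\theta,z)=e^{|\theta-z|^2/(2t)}\Gamma_s(\theta)$. There are a constant $C=C(d,s,t)$ and a continuous function $c>0$ such that, for all $\theta,\eta,z$,*
$$(1+|\theta-\eta|)^2(h(\theta)-h(\eta))^2\le C\,[W(\theta,z)+W(\eta,z)], \tag{6}$$
$$\Phi(h(\theta),c(z))\le C\,W(\theta,z). \tag{7}$$

*Proof.* Write $r=|\theta-z|$. On the segment from $\theta$ to $z$, Jensen's inequality gives
$$|\nabla h|^2\le C\int_{B(\theta,r+1)}|\nabla j|^2\le Ce^{(r+1)^2/(2s)}\Gamma_s(\theta).$$
Hence, whenever $0<u<s$,
$$(h(\theta)-h(z))^2\le C(d,u,s)\,e^{r^2/(2u)}\,\Gamma_s(\theta). \tag{8}$$
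Fix $u\in(t,s)$, and fix $\varepsilon\in(0,1)$ with $(1+\varepsilon)^2t<u$.

For (6), assume by symmetry that $r':=|\eta-z|\le r$. There are two cases.

* If $r'\le\varepsilon r$, then $|\theta-\eta|\le(1+\varepsilon)r$. By (8) applied to the pair $\theta,\eta$, the left side of (6) is at most
$$C(1+r)^2e^{(1+\varepsilon)^2r^2/(2u)}\Gamma_s(\theta)\le CW(\theta,z).$$
* If $r'>\varepsilon r$, then $|\theta-\eta|\le 2r\le2r'/\varepsilon$. Compare both $h(\theta)$ and $h(\eta)$ with $h(z)$, using (8). The left side of (6) is at most
$$C(1+r)^2e^{r^2/(2u)}\Gamma_s(\theta)+C(1+r')^2e^{r'^2/(2u)}\Gamma_s(\eta),$$
which suffices because $t<u$.

For (7), let $\sigma=s-u$ and $c(z)=h(z)+\Gamma_\sigma(z)^{1/2}$. Apply (8) with $(\sigma/2,\sigma)$ in place of $(u,s)$ and with $\theta$ and $z$ exchanged. This gives $h(\theta)\le Ce^{r^2/(2\sigma)}c(z)$, so
$$1+\log_+\big(h(\theta)/c(z)\big)\le C(1+r^2).$$
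By Cauchy–Schwarz, $|y-\theta|^2/s\le|y-z|^2/\sigma+r^2/u$. Hence $\Gamma_\sigma(z)\le e^{r^2/(2u)}\Gamma_s(\theta)$. Together with (8), this gives
$$(h(\theta)-c(z))^2\le Ce^{r^2/(2u)}\Gamma_s(\theta).$$
The function $\Phi(v,1)/(v-1)^2$ extends continuously to $[0,\infty)$ and is $O(\log v)$ at infinity. Therefore $\Phi(a,c)\le C(a-c)^2(1+\log_+(a/c))$. Combining this with the last two displays proves (7). ∎

Now take a $t$-localizing experiment, and fix $s$ with $t<s<\tau(\Pi)$. For every $r$,
$$\int(1+|\theta|^2)P_\theta(|T|\le r)\,d\Pi\le A\int(1+|\theta|^2)e^{-(|\theta|-r)_+^2/(2t)}d\Pi<\infty,$$
since $m_s(0)<\infty$. So $M$ is $\sigma$-finite, and the posterior exists and has finite second moments $M$-almost everywhere.

Since $Q_x(d\theta)M(dx)=P_\theta(dx)\Pi(d\theta)$,
$$\iint W(\theta,T(x))\,Q_x(d\theta)M(dx)\le A\int\Gamma_s\,d\Pi .$$
For $G=h^2\Pi$, minimizing over $c$ shows that
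$$Q_x(h^2)\,\mathrm{KL}(Q^G_x\|Q_x)=\inf_{c>0}\int\Phi(h,c)\,dQ_x .$$
Use (4), (6) and (7) with $z=T(x)$. We obtain
$$\mathcal K(G)+\int|\hat\psi_G-\hat\psi|^2dM_G\le CA\int\Gamma_s\,d\Pi, \tag{9}$$
where $C$ depends only on $d,s,t,\psi$.

Choose $s_k<\tau(\Pi)$ increasing to $\tau(\Pi)$. By recurrence and (5), there is a cutoff $j_k$ for $B(0,k+1)$ with $\int\Gamma_{s_k}d\Pi\le1/k$. Let $h_k$ be its average over unit balls. This choice involves only $\Pi$.

Since $\Gamma_s$ increases with $s$, the right side of (9) is at most $CA/k$ once $s_k\ge s$. Each $G_k$ has compact support and hence finite Bayes risk. Blyth's method gives the last assertion of the theorem. ∎

## 4. Proof of Theorem 1

### Below the critical variance

Let $t<\tau$. Property (R) was noted after (1). The normal experiment is $t_1$-localizing for every $t_1\in(t,\tau)$, with $T=X$. So Theorem 3 gives (A) and (L). Property (E) follows from (2) and (3), applied to the functions $h_k$.

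For (P), let $\hat p$ and $\hat p_k$ be the predictive densities under $\Pi$ and $G_k$. The $G_k$-integrated risk of a predictive density $q$ exceeds the finite Bayes risk by $\int\mathrm{KL}(\hat p_k\|q)\,dM_{G_k}$. If $q$ is at least as good as $\hat p$, then
$$\int\mathrm{KL}(\hat p_k\|q)\,dM_{G_k}\le\int\mathrm{KL}(\hat p_k\|\hat p)\,dM_{G_k}\le\mathcal K(G_k)\to0,$$
where the second inequality is data processing. Pinsker's inequality gives $\int\|q-\hat p\|_1^2\,dM_{G_k}\to0$. By Fatou's lemma, $q=\hat p$ almost everywhere.

### Above the critical variance

**Lemma 7.** *Let $t$ be allowed. Suppose that $0\le h_k\in L^2(\Pi)$, that $D_t(h_k)\to0$, and that $\liminf_k\int_Bh_k^2\,d\Pi>0$ for some ball $B$. Then $t\le\tau(\Pi)$.*

*Proof.* Fix $s\in(0,t)$. By (1), there is $\kappa>0$ such that $Q^v_x\ge\kappa\,\Pi|_B$ for all $|x|\le1$ and $v\in[s,t]$. Hence
$$D_t(h_k)\ge \kappa^2\,|B(0,1)|\Big[\Pi(B)\int_Bh_k^2\,d\Pi-\Big(\int_Bh_k\,d\Pi\Big)^2\Big].$$
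It follows that $\liminf_k\int_Bh_k\,d\Pi>0$. So there is $\kappa'>0$ such that, for large $k$,
$$j_{k,v}(x):=Q^v_x(h_k)\ge\kappa'\qquad(|x|\le1,\ s\le v\le t).$$

Put $w_v=j_{k,v}^2m_v$. By Jensen's inequality, $\int w_v\le\int h_k^2\,d\Pi$. Both $m_v$ and $j_{k,v}m_v$ solve the heat equation for $v<t$ and are continuous up to $v=t$. A direct calculation gives
$$(\partial_v-\tfrac12\Delta)w_v=-|\nabla j_{k,v}|^2m_v .$$
Let $\chi$ be a smooth cutoff for $B(0,1)$. Integrate this identity against $\chi(x/L)$ and let $L\to\infty$. The Laplacian term is $O(L^{-2})$, so
$$\int_s^t\!\!\int|\nabla j_{k,v}|^2m_v\,dx\,dv\le\int w_s-\int w_t\le\int h_k^2\,d\Pi-\int w_t=D_t(h_k).$$

By this bound and (1), we can choose $v_k\in(s,t)$ so that $f_k=j_{k,v_k}$ satisfies $\int|\nabla f_k|^2m_s\to0$. Also $f_k\in L^2(m_s)$. The functions $\min(f_k/\kappa',1)\,\chi(x/L_k)$ are cutoffs for $B(0,1)$, and their energies tend to zero if $L_k$ grows fast enough. Thus $m_s$ is recurrent for every $s<t$. ∎

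Let $t>\tau$ be allowed. Property (R) fails by definition, and (A) fails by (B1). Property (E) fails by (2) and Lemma 7.

Suppose (L) held. Finiteness of $\mathcal K(G_k)$ forces $G_k\ll\Pi$, so we can write $G_k=h_k^2\Pi$. Vague convergence gives $\liminf G_k(B)\ge\Pi(B)$ for open balls $B$. Then (3) and Lemma 7 give $t\le\tau$, a contradiction.

For (P) we use the reduction to a sufficient statistic from [12]. Put
$$v=(1/t+1/t')^{-1},\qquad U=v(X/t+Y/t').$$
Then $U\sim N(\theta,vI)$, and $X$ given $U$ is $N(U,(t-v)I)$ for every $\theta$.

Regard $U$ as a parameter with prior $\Pi'=m_v(u)\,du$, sampling kernel $P'$ of variance $t-v$, and posterior kernel $Q'$. Since $\Pi'*\varphi_s=m_{v+s}$, we have $\tau(\Pi')=(\tau-v)_+<t-v$. By the failure of (E) just proved, the chain $P'Q'$ is not locally recurrent. So there is a set $S$ such that, from a subset of $S$ of positive Lebesgue measure, return to $S$ is not certain.

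Let $f(u)$ be $1$ plus the probability of visiting $S$ at some time $\ge0$, starting from $u$. Then $1\le f\le2$ and $P'Q'f\le f$, with strict inequality on a set of positive Lebesgue measure. Under $\hat p(\cdot|x)$ the variable $U$ has law $Q'_x$. Hence
$$\tilde p(y|x)=\hat p(y|x)\,\frac{f(U(x,y))}{Q'f(x)}$$
is a predictive density. By Jensen's inequality, for every $\theta$,
$$E_\theta\log(\tilde p/\hat p)\ge E_\theta[\log f(U)-\log P'Q'f(U)]>0 .$$
So $\tilde p$ dominates $\hat p$, unless the risk of $\hat p$ is infinite everywhere. In that case the $N(x,(t+t')I)$ density dominates $\hat p$. This proves Theorem 1. ∎

### Proof of Corollary 4

For part 1, pass to the sample mean, which has variance $\sigma^2/n$. Admissibility gives $\sigma^2/n\le\tau$, and so $\sigma^2/n'<\tau$ for every $n'>n$. Part 2 follows from the cutoff criterion.

For part 3, $\Pi$ has polynomial growth, so every $s$ is allowed. Let $\beta(x)=(2+|x|)^{-2}\log^{-2}(2+|x|)$. Since $\beta(x+z)\le C(1+|z|)^4\beta(x)$,
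$$\int\beta\, m_s\le C_s\int\beta\,d\Pi<\infty .$$
Let $j_k$ be $2-\log|x|/\log k$, truncated to $[0,1]$. Then $|\nabla j_k|^2\le C\beta\,1_{\{|x|\ge k\}}$. Hence $\int|\nabla j_k|^2m_s\to0$ for every $s$. ∎

## 5. Proof of Theorem 2

Take $t=1$ and, until Step 5, $d=1$. Write $m=m_1$ and $\delta=\delta_1$.

We construct $m$ so that $\int^\infty1/m$ diverges only because of a sequence of narrow valleys. The right side of each valley is much steeper than its left side. A second integration by parts in Stein's identity then allows an improvement to skip these valleys.

### Step 1. The prior

Let $b_n=e^{n^2}$ for $n\ge0$. Choose $0=c_0<c_1<\cdots$ with $c_n-c_{n-1}\ge10b_n$, and put $I_n=[c_{n-1},c_n]$. Step 3 imposes a further lower bound on the $c_n$. The constants in Steps 1–3 do not depend on the choice of the $c_n$.

Define falling and rising exponentials
$$f_n(x)=b_n^{-1}e^{-b_n(x-c_n)}\quad(n\ge0),\qquad r_n(x)=b_{n-1}^{-1}e^{b_n(x-c_{n-1})}\quad(n\ge1).$$
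The prior density is $p=\sum_{n\ge0}p_n$, where
$$p_0(\theta)=\frac1{1+e^{\theta+1/2}},\qquad p_n=\frac{e^{-b_n^2/2}}{1/r_n+1/f_n}\quad(n\ge1).$$
We have $|p_n^{(k)}|\le C_kb_n^kp_n$, with $C_1=1$, and $p_n\le r_n$ for $n\geq1$. So the series converges locally uniformly with all its derivatives, and $p$ is smooth and positive.

Put $q_n=p_n*\varphi_1$, so that $m=\sum q_n$. Convolution with $\varphi_1$ multiplies $r_n$ and $f_n$ by $e^{b_n^2/2}$. Therefore
$$q_0\le\min(1,f_0),\qquad q_n\le\min(r_n,f_n)\ \ (n\ge1),\qquad |q_n'|\le b_nq_n. \tag{10}$$
In particular $m$ is finite, and it is bounded on $(-\infty,0]$.

Let $Z$ be standard normal and $n\ge1$. Exponential tilting gives
$$q_n(x)=f_n(x)\,E\Big[\big(1+(f_n/r_n)(x-b_n+Z)\big)^{-1}\Big].$$
Apply Jensen's inequality, using $E\,e^{-2b_n(Z-b_n)}=e^{4b_n^2}$. The same argument works with $f_n$ and $r_n$ exchanged. We get
$$\frac1{q_n}\le\frac1{f_n}+\frac{e^{4b_n^2}}{r_n},\qquad \frac1{q_n}\le\frac1{r_n}+\frac{e^{4b_n^2}}{f_n}. \tag{11}$$
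Use the first bound on the right half of $I_n$ and the second on the left half. Each half has length at least $5b_n$. So on $I_n$,
$$\frac1m\le\frac1{r_n}+\frac1{f_n}+e_n,\qquad\text{where } 0\le e_n\le1\text{ and }\int_{I_n}e_n\le2e^{-b_n^2}. \tag{12}$$
In particular $1/m\le3b_n$ on $I_n$.

### Step 2. The valleys and recurrence

For $n\ge1$ put
$$z_n=c_n-\frac n{b_{n+1}},\qquad\lambda_n=\frac n{b_n},\qquad V_n=[z_n-\lambda_n,\,z_n].$$
Note that $z_n-2\lambda_n>c_n-1$. We claim that
$$m=f_n\,(1+O(e^{-n}))\quad\text{uniformly on }[c_n-1,z_n]. \tag{13}$$

On this interval $e^{4b_n^2}f_n/r_n\le e^{2b_n-6b_n^2}$. So (11) gives the lower bound.

For the upper bound we use (10). First, $q_n\le f_n$. Second,
$$q_{n+1}/f_n\le r_{n+1}/f_n=e^{-(b_n+b_{n+1})(c_n-x)}\le e^{-n}.$$
The remaining terms sum to at most $\sum_{k<n}f_k+\sum_{k\ge n+2}r_k=O(e^{-9b_n})$, whereas $f_n\ge1/b_n$. This proves (13).

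Now
$$\int_{V_n}\frac1{f_n}=e^{-nb_n/b_{n+1}}(1-e^{-n})\to1 .$$
By (13), $\int_0^\infty1/m=\infty$. Since $m$ is bounded on $(-\infty,0]$, it follows that **$m$ is recurrent**.

On the other hand, (12) gives $\int_{I_n}1/m=O(1)$ and
$$\int_{I_n\setminus V_n}\frac1m\le\frac{b_{n-1}}{b_n}+e^{-n}+\frac{nb_n}{b_{n+1}}+2e^{-b_n^2}=O(e^{-n}). \tag{14}$$

### Step 3. Growth of the risk

For $x\le c_n$, (10) gives
$$|m'|\le b_{n+1}m+\sum_{k\ge n+2}b_ke^{-b_k}\le b_{n+1}m+C.$$
Hence $|m'/m|\le C_0b_{n+1}$ on $I_n$, for an absolute constant $C_0$. On $(-\infty,0]$ we have $m\ge q_0(0)$, so $m'/m$ is bounded there.

Let $\omega_1(r)=\min\{r,\ \omega(r/2)/3\}^{1/2}$. Choose the $c_n$ so large that $\omega_1(c_n)\ge C_0b_{n+2}$ for all $n\ge1$. Then
$$|\delta(x)-x|=|m'(x)/m(x)|\le C+\omega_1(|x|). \tag{15}$$
Since $\omega_1(|\theta+Z|)^2\le\omega(|\theta|)/3+2|Z|$, we obtain $R(\theta,\delta)\le C+\omega(|\theta|)$.

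### Step 4. A better estimator

Define a continuous function $H\ge0$ as follows. It has slope $+1$ on each interval $[z_n-2\lambda_n,z_n-\lambda_n]$, has slope $-1$ on each $V_n$, and vanishes elsewhere.

The derivative $\delta'=1+(\log m)''$ is the posterior variance, so it is nonnegative. Integrating by parts twice,
$$\int_{I_n}H\delta'=\lambda_n^2+\log m(z_n-2\lambda_n)-2\log m(z_n-\lambda_n)+\log m(z_n).$$
This is $O(e^{-n})$ by (13), because $\log f_n$ is affine. Also $1+H'=0$ on $V_n$, so (14) gives $\int_{I_n}(1+H')^2/m=O(e^{-n})$.

Define
$$g=H\delta'+\frac{(1+H')^2+e^{-n}}m\quad\text{on }I_n,\qquad y(x)=\int_x^\infty g .$$
The preceding estimates show that $0\le y\le Ce^{-n}$ on $I_n$. Fix $N\ge1$ such that $y^2\le e^{-n}$ on $I_n$ for all $n>N$. In particular $y(c_N)<1/2$. From now on, set $H=0$ on $(-\infty,c_N]$.

Let $F$ be the continuous function that is $0$ on $(-\infty,c_N-1]$, is affine on $[c_N-1,c_N]$, and equals $1-y$ on $[c_N,\infty)$. Put $J=F+H'$.

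Almost everywhere on $(c_N,\infty)$ we have $F'=g$, and so
$$\frac{J^2}m\le\frac{2(1+H')^2+2y^2}m\le2(F'-H\delta').$$
On $(c_N-1,c_N)$ we have $J^2\le1$ and $F'\ge1/2$. Choose $\varepsilon\in(0,1)$ smaller than the minimum of $m$ on $[c_N-1,c_N]$. Then
$$\varepsilon J^2/m-2F'+2H\delta'\le0\quad\text{a.e. on }\mathbb R, \tag{16}$$
with strict inequality on $(c_N-1,c_N)$.

We show that
$$\tilde\delta=\delta-\varepsilon J/m$$
has smaller risk than $\delta$ everywhere. Fix $\theta$ and let $\rho(x)=\varphi_1(x-\theta)/m(x)$. Then
$$\rho'=(\theta-\delta)\rho,\qquad\rho''=\big((\theta-\delta)^2-\delta'\big)\rho\ \ge\ -\delta'\rho. \tag{17}$$
By (15), $1/m\le\exp(C+C|x|^{3/2})$. The functions $F$ and $J$ are bounded, and $F'$ and $H\delta'$ are integrable. So the integrals below converge, and boundary terms at infinity vanish.

Expanding the squared error gives
$$R(\theta,\tilde\delta)-R(\theta,\delta)=\varepsilon\int\Big(\frac{\varepsilon J^2}m\rho+2J\rho'\Big).$$
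We have $\int F\rho'=-\int F'\rho$. On each interval $[z_n-2\lambda_n,z_n]$, (17) gives
$$\int H'\rho'=-\int H\rho''\le\int H\delta'\rho .$$
Therefore, by (16),
$$R(\theta,\tilde\delta)-R(\theta,\delta)\le\varepsilon\int\Big(\frac{\varepsilon J^2}m-2F'+2H\delta'\Big)\rho<0 .$$

### Step 5. Higher dimensions

Use the prior density $p(\theta_1)\prod_{i\ge2}(\pi\cosh\theta_i)^{-1}$. Its marginal is $m(x_1)\mu(x')$, where $x'=(x_2,\dots,x_d)$ and $\mu$ is a probability density with $|\partial_i\log\mu|\le1$. So the last $d-1$ coordinates contribute bounded risk. The first coordinate is improved by Step 4.

Let $j$ be a one-dimensional cutoff and $\chi$ a smooth cutoff for the unit ball of $\mathbb R^{d-1}$. As $L\to\infty$, the energy of $j(x_1)\chi(x'/L)$ tends to $\int (j')^2m$. Hence the marginal is recurrent. ∎

## 6. Proof of Proposition 5

Rescale so that $t=1$. The Jacobian of $\delta$ is the posterior covariance, so $\delta$ is $\Lambda$-Lipschitz for some $\Lambda\ge1$. Put
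$$w(\theta,x)=2\Lambda+|\theta-\delta(x)|.$$
Then $|\nabla_xw|\le w/2$ and $Q_x(w^2)\le C_1:=8\Lambda^2+2d\Lambda$.

For a cutoff $j$, define
$$h(\theta)=\frac{E_\theta[w(\theta,X)j(X)]}{E_\theta\, w(\theta,X)}\in[0,1].$$
The function $x\mapsto w(\theta,x)(j(x)-h(\theta))$ has mean zero under $P_\theta$. The Gaussian Poincaré inequality [6] gives
$$E_\theta[w^2(j-h)^2]\le2E_\theta[w^2|\nabla j|^2]+\tfrac12E_\theta[w^2(j-h)^2].$$
Absorb the last term and integrate against $\Pi$:
$$\iint w^2\,(j(x)-h(\theta))^2\,Q_x(d\theta)\,m(x)\,dx\le4C_1\int|\nabla j|^2m. \tag{18}$$
In particular $h\in L^2(\Pi)$. The Bayes risk of $G=h^2\Pi$ is finite, since $X$ has constant risk.

Because $w\ge2$, we have $|\theta-\eta|\le w(\theta,x)w(\eta,x)$. Insert this in (4), compare both values of $h$ with $j(x)$, and use (18). This gives
$$\int|\delta_G-\delta|^2dM_G\le16C_1^2\int|\nabla j|^2m ,$$
where $\delta_G$ is the posterior mean under $G$.

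Take cutoffs $j_k$ for $B(0,k)$ whose energies tend to zero. The corresponding $h_k$ tend to $1$ pointwise, and Blyth's method applies. ∎
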